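\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}\newcommand{\E}{\mathcal E}\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}\newcommand{\si}{\sigma}\newcommand{\ep}{\varepsilon}
\newcommand{\tO}{\tilde O}\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\it Proof.} }
\begin{document}

\title{The optimal rate of strong approximation for the random walk on planar supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the variable speed random walk on the infinite cluster of Bernoulli bond percolation on $\Z^2$ with $p\in(1/2,1)$.
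We couple $X$ with a Brownian motion so that the two paths stay within $(\log T)^{3/2}(\log\log T)^C$ up to time $T$.
We also show that under every coupling their distance is at least $c(\log T)^{3/2}$.
The optimal error is therefore $(\log T)^{3/2+o(1)}$, whereas it is of order $\log T$ for the walk on $\Z^2$.
\end{abstract}

\section{Introduction}
A strong approximation puts a random walk and a Brownian motion on one probability space so that their paths are close.
For the simple random walk on $\Z^d$, the best possible error up to time $T$ is of order $\log T$.
This is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}; see \cite{Za} for $d\ge2$.

The walk on a supercritical percolation cluster resembles the walk on $\Z^d$ in many ways.
It satisfies Gaussian heat kernel bounds \cite{Ba}, a quenched invariance principle \cite{BB,MP,SS} and a quantitative local limit theorem \cite{DG}.
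Abe \cite{Ab} found a limit to this resemblance.
He proved that the largest effective resistance in the giant cluster of a box of side $n$ has order $\log n$, and that dead ends of logarithmic length change the order of the cover time when $d\ge3$.
In the plane, both quantities have the same order as on the full lattice.

Biskup \cite[Section 4.4]{Bi} asked for the rate of convergence in the invariance principle, and Dario and Gu \cite{DG} raised the problem of an analogue of \cite{KMT} on the cluster.
Gu, Su and Xu \cite{GSX} constructed, for every $d\ge2$, a coupling with expected error $T^{1/3+o(1)}$.
They put forward the scheme of \cite{KMT}, with its rate $\log T$, as a candidate for the optimum.

In this paper we determine the optimal rate in the plane, up to a power of $\log\log T$.
It is polylogarithmic but larger than $\log T$, and it is governed by the resistances studied in \cite{Ab}.

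To state the results we need some notation.
Fix $p\in(1/2,1)$, let $\mathbb P$ be the law of bond percolation $\omega$ on $\Z^2$, and let $\C$ be the infinite cluster.
Put $\theta=\mathbb P(0\in\C)$, and write $x\sim y$ if $\{x,y\}$ is an open edge of $\C$.
As in \cite{DG,GSX}, $X$ is the Markov process on $\C$ with generator
$$\LL h(x)=\sum_{y\sim x}(h(y)-h(x)).$$
Its law started from $x$ is $P_x$, and its symmetric heat kernel is $p_t(x,y)$.
We write $B$ for a standard planar Brownian motion.

\begin{thm}\label{upper}
There exist $\si,C>0$, depending only on $p$, such that the following holds for almost every $\omega$ and every $x\in\C$.
There is a coupling of $P_x$ and $B$ under which, almost surely, for all large $T$,
$$\sup_{t\le T}|X_t-x-\si B_t|\le(\log T)^{3/2}(\log\log T)^C.$$
\end{thm}

\begin{thm}\label{lower}
There exists $c>0$ such that the following holds for almost every $\omega$ and every $x\in\C$.
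Under every coupling of $P_x$ and $B$, almost surely, for all large $T$,
$$\sup_{t\le T}|X_t-x-\si B_t|\ge c(\log T)^{3/2}.$$
\end{thm}

\begin{rem}
The worst trap met by time $T$ has volume $(\log T)^2$ and lies behind a resistance $\log T$.
Its mean holding time is the product $(\log T)^3$, and the optimal error is the square root of this time.
\end{rem}

\begin{rem}
We do not know whether the power of $\log\log T$ can be removed.
For $d\ge3$ the same traps suggest the exponent $(2d-1)/(2d-2)$, but our proof of the upper bound is planar and we make no claim there.
\end{rem}

The paper is organized as follows.
Section \ref{sec2} contains the percolation estimates.
Its main point is that Talagrand's convex distance inequality compares every box of polylogarithmic size with an average of typical boxes, outside defects of total diameter about $\log T$.
For larger boxes we use the locality of the homogenization commutator, an idea from \cite{AKM,DGO}.
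The only result of quantitative homogenization that we quote is Dario's corrector bound \cite{Da}.
In Subsections \ref{s31} and \ref{s32} we prove Theorem \ref{lower}, and reduce Theorem \ref{upper} to a coupling of midpoints by the dyadic scheme of \cite{KMT}.
Subsections \ref{s33}--\ref{s35} give heat kernel estimates with the exact Gaussian exponent, using the methods of Nash and Davies \cite{Dav}.
They reach down to times near $(\log T)^2$, which is far below the holding time of the traps.
Subsection \ref{s36} turns these estimates into couplings, using the Ornstein--Uhlenbeck flow as in \cite{OV}.

Throughout, $c$ and $C$ are positive constants that may change from line to line.
From now on $T$ is a large power of $2$, and
$$\la=\log T.$$
We write $A\lesssim A'$ if $A\le(\log\la)^CA'$, and $\tO(A)$ for a quantity of absolute value $\lesssim A$.
A property of $\omega$ holds {\it with high probability} (w.h.p.) if it fails with probability at most $T^{-2}$.
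The square of radius $r$ centred at $x$ is $Q(x,r)$, the concentric dilates of a square $Q$ are $cQ$, and $\Lambda=Q(0,T^2)$.
Norms $\|\cdot\|=\|\cdot\|_2$ and $\|\cdot\|_1$ refer to counting measure, and $\ip\cdot\cdot$ is the inner product on $\C$.
Gradients of functions on $\C$ are taken over open edges only, and $\E(h)=\|\nabla h\|^2$.
Finally, $g_t(y)=(2\pi\si^2t)^{-1}e^{-|y|^2/(2\si^2t)}$.

\section{Percolation estimates}\label{sec2}
(1) Known estimates

Call $x$ {\it $n$-good} if $Q(x,n)$ contains an open path of diameter at least $n$, and any two such paths in $Q(x,3n)$ are connected in $Q(x,6n)$.
Each of the following events has probability at most $Ce^{-cn}$ (see \cite{AP,Gr,PP}):
\begin{itemize}
\item $x$ is not $n$-good;
\item $Q(x,n)\cap\C=\emptyset$;
\item $x$ lies in a finite cluster of diameter at least $n$;
\item $x,y\in\C$ are at graph distance at least $n$, where $n\ge C|x-y|$.
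\end{itemize}

There is a sublinear map $\chi:\C\to\R^2$, unique up to an additive constant, such that $\Psi(x)=x+\chi(x)$ is harmonic.
Its increments are stationary, and by \cite[Theorem 1]{Da} there is $s>0$ with
\begin{equation}\label{dario}
\mathbb E\exp\Big[\Big(\frac{|\chi(x)-\chi(y)|1_{\{x,y\in\C\}}}{C\log^{1/2}(2+|x-y|)}\Big)^s\Big]\le2.
\end{equation}

Since $X$ is a lazy walk run by a Poisson clock, the Carne--Varopoulos bound \cite[Chapter 13]{LP} gives, for every $\omega$ and $r\ge1$,
\begin{equation}\label{CV}
P_x\Big(\sup_{s\le t}|X_s-x|\ge r\Big)\le C(t+r)^2e^{-cr^2/(t+r)}.
\end{equation}
We also use Caccioppoli's inequality: a function that is harmonic on $\C\cap2Q$, with oscillation at most $\ell$ there, has energy at most $C\ell^2$ in $Q$.

\medskip\noindent(2) Regular squares

Let $[x]$ be the vertex of $\C$ nearest to $x$ in $\ell^\infty$, with a translation invariant rule for ties.
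Put $\tilde h(x)=h([x])$.
We extend $\chi$ to $\Z^2$ as $\tilde\chi$ and keep the formula $\Psi=x+\chi$.
Let $\nabla_k$ be the forward difference in direction $e_k$, and let $a_k(x)$ be the indicator of $x\sim x+e_k$.
The rows of the matrix field $j_{ik}=a_k\nabla_k\Psi_i$ are divergence free on $\Z^2$.
By lattice symmetry $\mathbb Ej=\bar aI$ for a scalar $\bar a$, and $\mathbb E\nabla\chi=0$ by (\ref{dario}).
We set
$$\Xi=j-\bar a\nabla\Psi,\qquad \si^2=2\bar a/\theta.$$
Then $\mathbb E\,\Xi=0$ and $\bar a\Delta\chi=-\operatorname{div}\Xi$.

For a map $\Phi$ let $\Gamma_\Phi(x)=\sum_{y\sim x}(\Phi(y)-\Phi(x))^{\otimes2}$.
If $J$ has divergence free rows and $\phi$ has finite support, summation by parts gives
\begin{align}
\sum_x\phi\,(\Gamma_\Phi)_{il}&=\sum_{x,k}(2\phi+\nabla_k\phi)\,a_k\nabla_k\Phi_i\nabla_k\Phi_l,\label{sbp1}\\
\sum_{x,k}\phi\,J_{ik}\nabla_k\Phi_l&=\sum_x\phi\,J_{il}-\sum_{x,k}(\Phi_l-x_l)(x+e_k)\,J_{ik}\nabla_k\phi.\label{sbp2}
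\end{align}
Taking $\Phi=\Psi$, $J=j$ and slowly varying $\phi$ shows that $\mathbb E\Gamma_\Psi=2\bar aI$. Hence $\si>0$.

For a square $Q$ of side $r$, let $\ell(Q)$ be the least $\ell\ge\log(2+r)$ such that the following hold in $3Q$.
\begin{itemize}
\item[(R1)] $|[x]-x|\le\ell$; finite clusters have diameter at most $\ell$; vertices $x,y\in\C$ are at graph distance at most $\ell|x-y|$.
\item[(R2)] The oscillation of $\chi$ is at most $\ell$.
\item[(R3)] $|\sum f\phi|\le\ell\|\nabla\phi\|_1$ for $f=1_\C-\theta$, for $f=j-\bar aI$, and for all $\phi$ supported in $3Q$.
\end{itemize}

\begin{lem}\label{reg}
For $q\ge2$, $\|\ell(Q)\|_{L^q(\mathbb P)}\le(C(q+\log r))^C$.
\end{lem}
\pf
For (R1) and (R2) this is a union bound.
For (R3), let $Q'$ be a square of dyadic side $s$, and resample $\omega$ outside $Q'$ to get $\omega'$.
Let $\ell\ge\log(2+s)$ satisfy (R1) and (R2) for $Q'$ in both configurations.
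At distance more than $\ell+2$ from the complement of $Q'$ the two clusters agree, and $h=\Psi-\Psi'$ is harmonic with oscillation at most $2\ell$.
By Caccioppoli's inequality, a Whitney square of side $d$ in this region contributes at most $C\ell d$ to $\sum|\nabla h|$.
Hence $|\sum_{Q'}(f-f')|\le C\ell^2s$.

Let $Y(Q')$ be the conditional expectation of $\sum_{Q'}f$ given the edges of $Q'$.
It is within $(C(q+\log s))^Cs$ of $\sum_{Q'}f$ in $L^q$.
Subtract from $Y(Q')$ the values of $Y$ at the four children of $Q'$.
These differences are centred, independent within a generation, and obey the same bound.
The Marcinkiewicz--Zygmund inequality, applied to each generation, gives
$$\Big\|\sum_{Q'}f\Big\|_{L^q}\le(C(q+\log s))^Cs.$$
Now expand $\phi$ in the Haar basis.
The means of $\phi$ on a square of side $s$ and on its parent differ by at most $C/s$ times the $\ell^1$ norm of $\nabla\phi$ on the parent.
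A union bound over the squares gives (R3). $\Box$

\medskip\noindent(3) Charts

A {\it chart of quality $L$} on a square $Q$ consists of a map $\Phi:\C\cap3Q\to\R^2$ and finitely many squares, called {\it defects}, of total side at most $L\la$.
Let $D$ be their union and $\C_0=\C\setminus D$.
For a square $U\subset Q$ of side at least $10L$, let $n(U)$ be the total side of the defects that meet $2U$.
With $\{h\}=\|\nabla h\|_1+\sqrt\la\|h\|+\|h1_D\|_1$, we require the following.
\begin{itemize}
\item[(C1)] $|\Phi(x)-x|\le L$. Each point of $2Q\setminus D$ is within $L$ of $\C$. Each vertex of $\C\cap Q$ is joined to $\C_0$ by an open path of length at most $L\la$.
\item[(C2)] For $x,y\in\C_0\cap2Q$, the effective resistance between $x$ and $y$ in $\C\cap Q(x,L|x-y|)$ is at most $L$.
\item[(C3)] $|\E(\Phi,h)|\le L(\sqrt\la+n(U))\E(h)^{1/2}$ for $h$ on $\C$ supported in $U$.
\item[(C4)] $|\ip h{\Gamma_\Phi-\si^2I}|\le L\{h\}$ for $h$ on $\C$, and $|\sum(1_\C-\theta)\phi|\le L\{\phi\}$ for $\phi$ on $\Z^2$, whenever the support is in $2Q$.
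\end{itemize}
Our squares $Q$ will have side much larger than $L\la$.
Then (C1), (C2) and $|D|\le(L\la)^2$ give, for $h$ supported in $Q$,
\begin{equation}\label{sup}
\max_{\C_0}h^2\le L\E(h),\qquad\|h1_D\|^2\le L^C\la^3\E(h).
\end{equation}

Put $\rho=\lceil(\log\la)^{C_1}\rceil$ with $C_1$ large.
Call a point {\it bad} if it is not $\rho$-good, and let $N(Q)$ be the number of bad points in $30Q$.

\begin{lem}\label{chart}
Fix $K\ge3$. The following hold w.h.p.

(a) Suitably normalized, $\Psi$ is a chart of quality $\la^C$ on $\Lambda$ with no defects.

(b) Every square $Q\subset\Lambda$ of side $\la^K$ has $N(Q)\lesssim\la$. It carries a chart of quality $(\log\la)^C$ whose defects have total side $\lesssim N(Q)$.
\end{lem}
\pf
(a) Lemma \ref{reg} gives $\ell(\Lambda)\le\la^C$.
By (R1), every lattice edge $\{x,y\}$ can be replaced by an open path from $[x]$ to $[y]$ of length at most $\la^C$.
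This gives (C2), by comparison with $\Z^2$, and $\|\nabla\tilde h\|_1\le\la^C\|\nabla h\|_1$.
Then (C4) follows from (\ref{sbp1}), (\ref{sbp2}) and (R3) with $\phi=\tilde h$.
Properties (C1) and (C3) are immediate.

(b) Badness has range $12\rho$ and probability at most $Ce^{-c\rho}$, so H\"older's inequality gives
\begin{equation}\label{Nmom}
\mathbb E\exp\big(N(Q)/(20\rho)^2\big)\le2.
\end{equation}
Hence $N(Q)\lesssim\la$ for all $Q$.

{\it The defects.}
Call $x\in3Q$ crowded if $Q(x,r)$ contains at least $r/\rho$ bad points for some $1\le r\le5\la^K$.
By Vitali's lemma, the crowded points are covered by squares of total side at most $C\rho N(Q)$.
Let $D^\circ$ be their union. The defects are these squares enlarged by $2\rho+2$.

Let $x,y\in3Q\setminus D^\circ$.
Choose $z$ uniformly on the central segment of length $|x-y|$ of their perpendicular bisector, and follow $[x,z]\cup[z,y]$ by a lattice path.
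This path visits a point $v$ with probability at most $C/(1+|v-x|)+C/(1+|v-y|)$.
Since $x$ and $y$ are not crowded, the sum of this bound over the relevant bad $v$ is at most $C\rho^{-1}\log\la\le1/2$.
Condition the path to avoid bad points.

Taking $y$ far from $x$, and recalling that finite clusters have diameter at most $C\la$, we see that all open paths of diameter $\rho$ in $Q(x,3\rho)$ belong to $\C$.
Along the conditioned path, consecutive vertices $[v]$ are joined by open paths of length at most $C\rho^2$.
Averaging gives a unit flow from $[x]$ to $[y]$ of energy $\lesssim1$, which proves (C2).
It also shows that, for $h$ supported in $Q$,
\begin{equation}\label{supt}
\max_{x\notin D^\circ}|\tilde h(x)|\lesssim\E(h)^{1/2}.
\end{equation}
Moreover, on edges off $D^\circ$ the $\ell^1$ and $\ell^2$ norms of $\nabla\tilde h$ are $\lesssim$ those of $\nabla h$.
The last part of (C1) follows from the estimate on graph distances in (1).

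{\it The map.}
Let $\mathcal A$ be the set of restrictions to $10Q$ of configurations $\omega'$ with $\ell(Q)\le\rho$, and fix one such extension for each element.
Lemma \ref{reg} gives $\mathbb P(\mathcal A)\ge1/2$.
Talagrand's inequality \cite[Theorem 4.1.1]{Ta} states that $\mathbb Ee^{d^2/4}\le1/\mathbb P(\mathcal A)$, where
$$d(\omega)^2=\min_\nu\sum_e\nu(\omega'_e\ne\omega_e)^2$$
and $\nu$ ranges over probability measures on $\mathcal A$.
So w.h.p.\ every $Q$ has a $\nu$ for which this sum is at most $100\la$.
Normalize each $\Psi'$ so that $|\Psi'-x|\le\rho$ on $3Q$, and put
$$\Phi=\int\Psi'\,d\nu,\qquad J=\int j'\,d\nu,\qquad\vartheta=\int1_{\C'}\,d\nu.$$
Then $|\Phi-x|+|J|\lesssim1$ and $J$ is divergence free.
Also (R3) holds for $J-\bar aI$ and $\vartheta-\theta$, with $\ell=\rho$.

In $\omega$ and in each $\omega'$, a point outside $D^\circ$ is in the infinite cluster if and only if it is connected to distance $2\rho$.
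Therefore, over points outside $D^\circ$ and the edges incident to them,
\begin{equation}\label{close}
\|a\nabla\Phi-J\|+\|1_\C-\vartheta\|\lesssim\sqrt\la.
\end{equation}

Put $\phi=\tilde h1_{\Z^2\setminus D^\circ}$.
For (C3), subtract $\sum J\nabla\phi=0$ from $\E(\Phi,h)$.
By (\ref{close}), edges off $D^\circ$ contribute $\tO(\sqrt\la\,\E(h)^{1/2})$.
Edges meeting $D^\circ$ contribute $\tO(n(U)\E(h)^{1/2})$ to $\E(\Phi,h)$, by Cauchy--Schwarz.
The $\tO(n(U))$ relevant boundary edges of $D^\circ$ contribute the same amount to $\sum J\nabla\phi$, by (\ref{supt}).

For (C4), note that $\|\nabla\phi\|_1+\sqrt\la\|\phi\|\lesssim\{h\}$.
We may replace $h$ by $\phi$ at a cost $\tO(\|h1_D\|_1)$.
Now use (\ref{sbp1}), (\ref{close}), (\ref{sbp2}) and (R3), in this order.
This gives $\ip h{\Gamma_\Phi}=2\bar aI\sum\phi+\tO(\{h\})$.
By (\ref{close}) and (R3) we also have $\ip h1=\theta\sum\phi+\tO(\{h\})$, as well as the second inequality of (C4).
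Since $2\bar a=\si^2\theta$, the proof is complete. $\Box$

\medskip\noindent(4) Large squares

Let $\|f\|_{-1,Q}$ be the supremum of $|\sum f\phi|$ over $\phi$ supported in $Q$ with $\|\nabla\phi\|\le1$.
Let $b=\nabla v$, where $\Delta v=\theta^{-1}1_\C-1$ in $\Lambda$ and $v=0$ outside.
We write $f_Q$ for the mean of $f$ on $Q$.

\begin{lem}\label{large}
There is $K_1$ such that the following holds w.h.p., where $S$ is the first power of $2$ above $\la^{K_1}$.
For every square $Q\subset Q(0,T^{3/2})$ of side $r\ge S$,
$$\|\Xi\|_{-1,Q}+\|1_\C-\theta\|_{-1,Q}+\|\chi-\chi_Q\|_{\ell^2(Q)}+\|b-b_Q\|_{\ell^2(Q)}\lesssim\sqrt\la\,r.$$
\end{lem}
\pf
{\it Step 1: locality.}
Let $f$ be $\Xi$ or $1_\C-\theta$.
Resample $\omega$ outside $Q(y,10s)$, and let $\ell$ be the larger of the two values of $\ell(Q(y,10s))$.
We claim that
\begin{equation}\label{loc}
\|f-f'\|_{-1,Q(y,s)}\le C\ell^C.
\end{equation}
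By (R2) and (R3), each of $f,f'$ has norm at most $C\ell s$, so we may assume $s\ge C\ell^2$.
Then the clusters agree in $Q(y,9s)$, and only $f=\Xi$ needs an argument.
We have $\Xi-\Xi'=a\nabla h-\bar a\nabla\tilde h$ with $h=\Psi-\Psi'$ harmonic.
By Caccioppoli's inequality and (R1), $\|\nabla\tilde h\|\le C\ell^C$ on $Q(y,2s)$.

Write $x_k=\Psi_k-\chi_k$, with $|\chi|\le\ell$.
Harmonicity of $h$ gives
$$\sum_x\phi\,a_k\nabla_kh=\sum_{x,l}\phi\,j_{kl}\nabla_l\tilde h+\sum_{x,l}\chi_k(x+e_l)\,a_l\nabla_lh\,\nabla_l\phi.$$
The last sum is at most $C\ell^C\|\nabla\phi\|$.
The divergence free field $j_k-\bar ae_k$ is the rotated gradient of a function $\psi$ on faces.
Two faces of $Q(y,2s)$ are joined by a unit dual flow whose gradient has $\ell^1$ norm at most $C\log s$ (telescope through averages at dyadic scales).
So (R3) bounds the oscillation of $\psi$ by $C\ell^2$.

Now $\sum\phi\,(j_k-\bar ae_k)\cdot\nabla\tilde h$ is the sum over faces of $\psi$ times the circulation of $\phi\nabla\tilde h$.
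These circulations sum to zero, and their $\ell^1$ norm is at most $C\|\nabla\phi\|\|\nabla\tilde h\|$.
This proves (\ref{loc}).

{\it Step 2: concentration.}
Let $(\zeta_{s,y})_{y\in s\Z^2}$ be the partition of unity by tent functions.
Put $f_s=\sum_y\zeta_{s,y}\,\mathbb E[f\mid\omega|_{Q(y,10s)}]$, and let $s_0=\la^{K_0}$.
Each of $f_{s_0}$ and $f_{2s}-f_s$ is a sum over $y$ of centred fields $Y_y$ depending only on $Q(y,30s)$, with
$$\Big|\sum Y_y\phi\Big|\le W_y\|\nabla(\zeta_{s,y}\phi)\|.$$
Let $q=100\la$.
For $f_{s_0}$, Lemma \ref{reg} gives $\|W_y\|_{L^2}\lesssim s_0$ and $\|W_y\|_{L^q}\le\la^Cs_0$.
For the differences, (\ref{loc}) gives $\|W_y\|_{L^q}\le\la^C$.
If $\phi$ is supported in $Q$ and $\|\nabla\phi\|\le1$, then
$$\|\nabla(\zeta_{s,y}\phi)\|^2\le C\log r,\qquad\sum_y\|\nabla(\zeta_{s,y}\phi)\|^2\le C(r/s)^2.$$

For independent centred $Y_y$ in a Hilbert space, \cite[Proposition 3.1]{GLZ} bounds the $L^q$ norm of $\|\sum Y_y\|$ by
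$$C\Big(\mathbb E\Big\|\sum Y_y\Big\|+\sqrt q\sup_{\|\phi\|\le1}\Big(\sum\mathbb E(Y_y,\phi)^2\Big)^{1/2}+q\big\|\max_y\|Y_y\|\big\|_{L^q}\Big).$$
Split the indices into boundedly many independent families.
In the norm $\|\cdot\|_{-1,Q}$ we obtain the bound
$$C\sqrt\la\,(r/s)\|W\|_{L^2}+C\la^{3/2}\|W\|_{L^q}.$$
Sum over $s=2^is_0\le r$.
The remainder $f-f_s$ at the last scale is bounded by (\ref{loc}).
If $K_0$ and then $K_1$ are large, the total is $\lesssim\sqrt\la\,r$.
Markov's inequality gives the first two estimates, for all $Q\subset\Lambda$.

{\it Step 3.}
Each component $u$ of $\chi$ or $b$ solves $\Delta u=\operatorname{div}f$, with $f$ as just estimated.
Multiply $f$ by a cutoff equal to $1$ on $Q/2$, and solve this equation on $Q$ with periodic boundary conditions.
By duality the mean zero solution has $\ell^2$ norm $\lesssim\sqrt\la\,r$, and it differs from $u$ by a function harmonic in $Q/2$.
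So the root mean square oscillation $M$ of $u$ satisfies $M(\eta Q)\le M(Q)/2+\tO(\sqrt\la)$ for a small constant $\eta$.
On squares of side $T^2$ we have $M\le\la^C$, by (R2) for $\chi$ and by the energy estimate for $b$.
Iteration finishes the proof. $\Box$

\medskip\noindent(5) Traps

Let $e$ be a unit lattice vector.
Let $A$ consist of the points $x+e,\dots,x+ke$ and a square $W$ of side $k$, lying beyond them, with a corner at $x+(k+1)e$.
We say that there is a {\it trap} at $(x,e)$ if:
\begin{itemize}
\item the straight path from $x$ to $W$ and the perimeter of $W$ are open;
\item all other edges leaving $A$ are closed;
\item at least $\theta k^2/2$ vertices of $W$ are connected to the perimeter.
\end{itemize}
This is a special open path in the sense of \cite{Ab}, with a large room at its end.

\begin{lem}\label{trap}
A trap is present with probability at least $e^{-Ck}$.
If it is, then with probability at least $e^{-Ck}$ the walk from $x$ jumps first to $x+e$ and then stays in $A$ for a time $k^4$.
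\end{lem}
\pf
The first two conditions prescribe at most $Ck$ edges.
Given them, the mean number of vertices in the third is at least $\theta k^2$, so it holds with probability at least $\theta/2$.

Take the test function equal to $i/k$ at $x+ie$ and to $1$ on the part of $W$ connected to the perimeter.
It shows that the principal Dirichlet eigenvalue of the trap is at most $Ck^{-3}$.
From a maximum point $z$ of the eigenfunction, the walk stays for a time $k^4$ with probability at least $e^{-Ck}$.
From $x+e$ it reaches $z$ before $x$ with probability at least $1/|A|$. $\Box$

\section{Proof of Theorem \ref{upper} and Theorem \ref{lower}}
\subsection{Lower bound}\label{s31}
{\it Proof of Theorem \ref{lower} via Theorem \ref{upper}.}
By translation we take $x=0$.
Let $k=\lfloor\eta\la\rfloor$ with $\eta$ small, and work under the joint law of $\omega$ and $X$.
When $X$ first reaches the boundary of $Q(0,3ki)$, the edges with an endpoint outside this square are independent of the past.
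Consider a trap pointing outwards from the current position.
By Lemma \ref{trap}, with conditional probability at least $T^{-C\eta}$, the walk spends a time $k^4$ in such a trap before it reaches the boundary of $Q(0,3k(i+1))$.

So the probability that the walk leaves $Q(0,T^{1/4})$ without doing so is summable over $T=2^n$.
By Theorem \ref{upper} it leaves this square before time $T$, for all large $T$.
Hence $[0,T]$ contains an interval of length $k^4$ on which $X$ has diameter at most $Ck$.

On the other hand,
$$P\Big(\sup_{s\le k^4-1}|B_s|\le\eta'k^{3/2}\Big)\le Ce^{-ck/\eta'^2}\le T^{-3}$$
for small $\eta'$.
By a union bound over integer starting times, almost surely for large $T$, $B$ has diameter at least $\eta'k^{3/2}$ on every interval of length $k^4$ in $[0,T]$.
Both events concern one marginal only, so they hold under any coupling. $\Box$

\subsection{Dyadic construction}\label{s32}
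Fix $K$ large. By (\ref{CV}), for $\la\le\tau\le T$, the walk moves by more than $K\sqrt{\la\tau}$ in time $2\tau$ with probability at most $T^{-5}$.

\begin{prop}\label{mid}
There are $C_0,K_4$ such that the following holds w.h.p., with $\tau_0=\la^2(\log\la)^{C_0}$ and $\tau_1=\la^{K_4}$.
Let $x,y\in\C\cap Q(0,2T)$, $\tau_0\le\tau\le T$ and $|x-y|\le K\sqrt{\la\tau}$.
Let $Z$ have law $\mu(z)=p_\tau(x,z)p_\tau(z,y)/p_{2\tau}(x,y)$, and put $\varsigma=\si\sqrt{\tau/2}$.
Then $Z$ can be coupled with a standard Gaussian vector $G$ so that, with probability at least $1-T^{-5}$:

(a) if $\tau\le\tau_1$, then $|Z-\frac12(x+y)-\varsigma G|\lesssim\la^{3/2}$;

(b) if $\tau>\tau_1$, then
$$\big|\Psi(Z)-\tfrac12(\Psi(x)+\Psi(y))-\varsigma G\big|\lesssim\sqrt\la\,(u^2+R)+\la1_{\{\log\tau\le\sqrt\la\}},$$
where $u^2=1+|\Psi(x)-\Psi(y)|^2/\tau$, and $R\ge0$ is a random variable with $Ee^R\le2$.

Part (b) also holds for $\mu=p_\tau(x,\cdot)$, with $y=x$ and $\varsigma=\si\sqrt\tau$.
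Moreover, the oscillation of $\chi$ on $Q(0,2T)$ is $\lesssim\la^{3/2}$.
\end{prop}

\noindent{\it Proof of Theorem \ref{upper} via Proposition \ref{mid}.}
Let $|x|\le T$.
Sample $(X_T,B_T)$, and then the midpoints of the dyadic intervals $I$ of $[0,T]$, from the longest down to length about $\tau_0$.
For $|I|=2\tau$ use the coupling of Proposition \ref{mid}, and give $B$ at the midpoint the mean of its two end values plus $\sqrt{\tau/2}\,G_I$.
If the endpoints violate the hypotheses, use the independent coupling.
Fill in the remaining intervals with bridges.
Each $G_I$ is independent of everything sampled before it, so $X$ and $B$ have the correct laws.

The error at a midpoint is the mean of the errors at the endpoints plus a new error.
So the error at a dyadic time is at most the sum of the new errors along a nested chain of intervals.
We measure it with $\Psi(X)$ for $\tau>\tau_1$ and with $X$ afterwards; the change costs $\tO(\la^{3/2})$.

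Outside an event of probability $T^{-2}$, all steps succeed, and every chain has
$$\sum R_I+\sum|G_I|^2\le C\la.$$
This follows from the conditional exponential moments and a union bound.
Let $\Delta_IB$ be the increment of $B$ over $I$.
The quantity $\Delta_IB/\sqrt{|I|}$ is $2^{-1/2}$ times its value for the parent, plus a bounded multiple of the parent's $G$.
Hence $\sum|\Delta_IB|^2/|I|\le C\la$ along each chain.

Since $u_I^2\le C\la$, the total error at the levels $\tau>\tau_1$ is $\lesssim\la^{5/2}$, which is less than $\sqrt{\tau_1}$.
Thus $u_I^2\le C(1+|\Delta_IB|^2/|I|)$, and so $\sum u_I^2\le C\la$.
These levels therefore contribute $\tO(\la^{3/2})$.
There are at most $C\log\la$ other levels, each contributing $\tO(\la^{3/2})$.
On the final intervals both paths move by at most $C\sqrt{\la\tau_0}\lesssim\la^{3/2}$.

We have a coupling on $[0,T]$ whose error is $\lesssim\la^{3/2}$ with probability at least $1-1/T$.
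Concatenate such couplings over blocks of lengths $T=2^{2^i}$.
By the Borel--Cantelli lemma and (\ref{CV}), the bound holds on all but finitely many blocks.
The bounds grow geometrically in $i$, so the theorem follows. $\Box$

\subsection{Tilted heat kernel}\label{s33}
Fix a chart of quality $L\ge(\log\la)^2$ on $Q$, and write $\Gamma=\Gamma_\Phi$.
{\it In this subsection only, $\lesssim$ and $\tO$ hide a power of $L$.}
Let $p^U$ be the heat kernel killed on leaving a square $U\subset Q$.

Let $\xi=|\xi|e$ with $|e|=1$ and $|\xi|\le L^{-2}$.
The weight $e^{\xi\cdot\Phi}$ is unsuitable on the defects, so we flatten it on slabs.
Let $\mathcal Z\subset\R$ be the $2L$-neighbourhood of the projection on $e$ of the defects meeting $2U$.
For a large constant $a$, put
$$\alpha(t)=e^{-L^{-a}\operatorname{dist}(t,\mathcal Z)},\qquad\psi'=|\xi|(1-\alpha),\qquad\varphi=\psi(e\cdot\Phi).$$
We normalize $\psi$ so that $|\varphi-\xi\cdot\Phi|\lesssim|\xi|n(U)$.
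We also write $\alpha$ for $\alpha(e\cdot\Phi)$, which equals $1$ on $D\cap U$, and we set $\E_\xi(h)=\E(h)+|\xi|^2\ip\alpha{h^2}$.

\begin{lem}\label{form}
For $h$ supported in $U$,
$$\ip h{e^\varphi\LL(e^{-\varphi}h)}\le-c\,\E_\xi(h)+\big(\tfrac12\si^2|\xi|^2+L^C\la|\xi|^4\big)\|h\|^2.$$
Consequently,
\begin{equation}\label{davies}
p^U_t(x,y)\le\exp\big(-\xi\cdot(y-x)+\tfrac12\si^2|\xi|^2t+\tO(|\xi|\la+\la|\xi|^4t)\big).
\end{equation}
\end{lem}
\pf
The left side is at most
$$-\E(h)+\sum_xh(x)^2\sum_{y\sim x}\big(\cosh(\varphi(y)-\varphi(x))-1\big).$$
Since $|\alpha'|\le L^{-a}\alpha$, the inner sum is $\frac12(1-\alpha)^2\,\xi\cdot\Gamma\xi+\tO(L^{-a}\alpha|\xi|^2+|\xi|^4)$.
Apply (C4) to $(1-\alpha)^2h^2$, which vanishes on $D$, and use (\ref{sup}):
$$\ip{(1-\alpha)^2h^2}{e\cdot\Gamma e}\le\si^2\ip{1-\alpha}{h^2}+\tO\big(\sqrt\la\|h\|\E(h)^{1/2}+L^{-a}\ip\alpha{h^2}\big).$$
The hidden powers do not depend on $a$.
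Take $a$ large and use Young's inequality.
The resulting $\ell^2$ bound on the conjugated semigroup gives (\ref{davies}). $\Box$

\medskip
For $x\in\C_0$ and $z\in\C\cap U$ define
$$k_t(z)=p^U_t(x,z)e^{\xi\cdot(\Phi(z)-\Phi(x))-\si^2|\xi|^2t/2},\qquad\bar k_t=g_t(\cdot-\Phi(x)-\si^2\xi t),$$
and $w_t=k_t-\theta^{-1}\bar k_t\circ\Phi$.
Extend $k_t$ and $w_t$ by zero.

\begin{lem}\label{L2}
Suppose that $1\le\tau\le e^L$ and $|\xi|^2\tau\le L^2\la$.
Suppose that $U$ has side at most $L^2\sqrt{\la\tau}$ and contains the $L\sqrt\tau$-neighbourhood of the segment $[x,x+\si^2\xi\tau]$.
Put
$$\kappa=|\xi|+\tau^{-1/2},\qquad\ep=\kappa\,n(U)+\kappa^2\sqrt{\la\tau}.$$
There is a constant $C_2$ with the following property.
If $\ep\le L^{-C_2}$, and either $n(U)=0$ or $\min(\la^3,|\xi|^{-2})\le L^{-C_2}\tau$, then $\|k_t\|_1\le2$ for $t\le\tau$, and
$$\max_{3\tau/4\le t\le\tau}\|w_t\|^2+\int_{3\tau/4}^\tau\E(w_t)\,dt\lesssim\ep^2/\tau.$$
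\end{lem}
\pf
Put $\NN(h)^2=\E_\xi(h)+\|h\|^2/\tau$ and $\LL_\xi h=e^{\xi\cdot\Phi}\LL(e^{-\xi\cdot\Phi}h)-\frac12\si^2|\xi|^2h$.
The adjoint of $\LL_\xi$ is $\LL_{-\xi}$, and $\partial_tk=\LL_\xi k$ in $U$.
Gaussian tails at the boundary of $U$ are at most $e^{-cL^2}\le\tau^{-100}$, and we omit them.

{\it Step 1: the residual.}
For smooth $F$ on $\R^2$ put
$$\mathcal R_\xi F=\LL_\xi(F\circ\Phi)-\big(\tfrac12\si^2\Delta F-\si^2\xi\cdot\nabla F\big)\circ\Phi.$$
Let $F^*(z)$ be the maximum of $\tau^{i/2}|D^iF|$ over $i\le3$ and the ball of radius $3L$ about $\Phi(z)$.
Let $A_i$ be the function $y\mapsto e^{\xi\cdot y}D^i(e^{-\xi\cdot y}F(y))$, evaluated at $\Phi$.
Taylor's formula gives
$$\mathcal R_\xi F=A_1\cdot\LL\Phi+\tfrac12A_2:(\Gamma-\si^2I)+\tO(\kappa^3F^*).$$
Apply (C3) to $hA_1$ and (C4) to $hA_2$, where $h$ is supported in $U$.
We have $\|\nabla h\|_1\lesssim\sqrt{\la\tau}\,\E(h)^{1/2}$, $\kappa\|h1_D\|_1\lesssim n(U)\NN(h)$ and $\kappa^3\lesssim\ep/\tau$.
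Hence
\begin{equation}\label{res}
|\ip h{\mathcal R_{\pm\xi}F}|\lesssim\ep\big(\NN(h)\max F^*+\tau^{-1}\ip{|h|}{F^*}\big).
\end{equation}

{\it Step 2: dissipation.}
The function $\varphi-\xi\cdot\Phi$ is small, and its gradient is $\tO(|\xi|\alpha)$.
So $\|h\|_*=\|e^{\varphi-\xi\cdot\Phi}h\|$ is comparable to $\|h\|$, and multiplication by this weight changes $\E_\xi$ by at most a factor $L^C$.
As $\la|\xi|^4\tau\le\ep^2$, Lemma \ref{form} gives
\begin{equation}\label{diss}
\ip h{\LL_\xi h}_*\le-L^{-C}\E_\xi(h)+\|h\|_*^2/\tau.
\end{equation}

{\it Step 3: the mass.}
Let $m=\max_{t\le\tau}\|k_t\|_1\ge1$. We claim that
\begin{equation}\label{nash}
\|k_t\|^2\lesssim m^2/(1+t).
\end{equation}
By (\ref{sup}), the Green function of $U$ at $(x,x)$ is at most $L$.
Since $p_t^U(x,x)$ decreases in $t$, we get $\|p_t^U(x,\cdot)\|^2\lesssim1/(1+t)$.
With tilt $L\xi$, the first display in the proof of Lemma \ref{form} bounds the squared weighted norm by $\exp(CL^4|\xi|^2t)$.
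H\"older's inequality between the tilts $0$ and $L\xi$ now gives (\ref{nash}) for $t\le L^{-4}|\xi|^{-2}$, because $\tau^{1/L}\le e$.
By (\ref{diss}) the bound persists up to time $L^C|\xi|^{-2}$, for any fixed $C$.

For later times, (\ref{sup}) gives $\|k\|^2\lesssim m\E(k)^{1/2}+|\xi|^{-2}\E_\xi(k)$.
So $Y=e^{-2t/\tau}\|k_t\|_*^2$ satisfies $Y'\le-L^{-C}\min(Y^2/m^2,|\xi|^2Y)$.
Therefore $Y\lesssim m^2/t+\exp(-L^{-C}|\xi|^2t)$, and (\ref{nash}) follows.

Integrating (\ref{diss}) over dyadic time intervals and using (\ref{nash}), we get $\int_0^\tau\NN(k_t)\,dt\lesssim m$.
Also $\partial_t\|k_t\|_1\le\ip{k_t}{\mathcal R_{-\xi}1}$.
By (\ref{res}), $m\le1+\tO(\ep)m$, and so $m\le1+\tO(\ep)\le2$.

{\it Step 4: test functions.}
Let $\tau/2\le t\le\tau$ and $\max F^*\lesssim1$. We claim that
\begin{equation}\label{weak}
|\ip{w_t}{F\circ\Phi}|\lesssim\ep.
\end{equation}
Suppose first that $F$ is supported within $\frac12L\sqrt\tau$ of the centre of $\bar k_t$.
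Put $F_s(y)=EF(y+\si^2\xi(t-s)+\si B_{t-s})$. Then
\begin{equation}\label{duh}
\ip{k_t}{F\circ\Phi}=\int\bar k_tF+\int_0^t\ip{k_s}{\mathcal R_{-\xi}F_s}\,ds.
\end{equation}
The last term is $\tO(\ep)$ by (\ref{res}) and Step 3.
By (C1) and (C4), $\theta^{-1}\ip{\bar k_t\circ\Phi}{F\circ\Phi}=\int\bar k_tF+\tO(\ep)$.
This proves (\ref{weak}) for such $F$.
Applied to a cutoff, it shows that $k_t$ has mass $1-\tO(\ep)$ in the central region.
The remaining mass is $\tO(\ep)$ by Step 3, so (\ref{weak}) holds in general.

{\it Step 5: conclusion.}
Take a smooth partition of unity $(F_i)$ at scale $r=L^{-a'}\sqrt\tau$.
Applying (\ref{weak}) to signed sums gives $\sum_i|\ip{w_t}{F_i\circ\Phi}|\lesssim\ep$.
For $C_2$ large, (C4) shows that each relevant $F_i\circ\Phi$ has mass at least $cr^2$ on $\C_0$, and $|D\cap U|\le r^2$.
Compare $w_t$ on $\C_0$ with its local weighted means, using (C2).
This yields
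$$\|w_t\|^2\le L^C\big(r^2\E(w_t)+\|w_t1_D\|^2\big)+L^{C(a')}\ep^2/\tau.$$
Here $\|w_t1_D\|^2\lesssim\min(\la^3,|\xi|^{-2})\E_\xi(w_t)$, and this term vanishes if $n(U)=0$.

Since $\partial_tw=\LL_\xi w+\theta^{-1}\mathcal R_\xi\bar k_t$, the estimates (\ref{res}) and (\ref{diss}) give, on $[\tau/2,\tau]$,
$$\partial_t\|w\|_*^2\le-L^{-C}\E_\xi(w)+C\|w\|_*^2/\tau+L^C\ep^2/\tau^2.$$
Choose $a'$ and then $C_2$ large.
By the previous inequality, half of the energy term dominates $2L^2\|w\|_*^2/\tau$, up to an error $\tO(\ep^2/\tau^2)$.
Gronwall's inequality completes the proof. $\Box$

\medskip
Let $x,y\in\C_0$ and $\xi=(\Phi(y)-\Phi(x))/(2\si^2\tau)$.
Suppose that Lemma \ref{L2} applies to $(x,\xi)$ and to $(y,-\xi)$, giving kernels $k$ and $k'$.
Both are approximated by the same Gaussian at time $\tau$, and
\begin{equation}\label{prod}
\ip{k_\tau}{k'_\tau}=e^{\si^2|\xi|^2\tau}p^U_{2\tau}(x,y).
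\end{equation}
By Cauchy--Schwarz and (C4),
\begin{equation}\label{llt}
p^U_{2\tau}(x,y)=\theta^{-1}g_{2\tau}(\Phi(y)-\Phi(x))(1+\tO(\ep)).
\end{equation}
If $|x-y|\le C\sqrt{L\la\tau}$ and $U=Q(x,L\sqrt{\la\tau})$, then (\ref{CV}) shows that killing changes the kernel by at most $e^{-cL^2\la}$.
This is negligible here and below, so in this case we use (\ref{davies}) and (\ref{llt}) for $p$ itself.

\subsection{Short times}\label{s34}
Fix a chart from Lemma \ref{chart}(b) on a square $Q$ of side $\la^{K_4+1}$.
Its quality $L$ is a power of $\log\la$.
Let $H$ be the hitting time of $\C_0$, and put $c_x(\beta)=E_xe^{-\beta H}$.
A tilde on $P$ or $E$ denotes the law reweighted by $e^{-\beta H}$.

By (C1), $E_xH\lesssim|D|\la\lesssim\la^3$, so that
\begin{equation}\label{tail}
P_x(H>t)\le2\exp(-L^{-C}t/\la^3).
\end{equation}
The function $v=c_\cdot(\beta)$ solves $\LL v=\beta v$ on $D$ and equals $1$ elsewhere.
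Testing with $1/v-1$ gives $\E(\log v)\le\beta|D|$.
The resistance from $x$ to $\C_0$ is $\lesssim\la$, and $\log c_x$ is convex in $\beta$. Hence
\begin{equation}\label{cx}
-\log c_x(\beta)\lesssim\sqrt\beta\,\la^{3/2},\qquad\tilde E_xH\lesssim\min(\la^3,\la^{3/2}/\sqrt\beta).
\end{equation}

\begin{prop}\label{short}
Let $C_0$ be large, $\tau_0\le\tau\le2\tau_1$, $x,y\in\C\cap Q/2$ and $|x-y|\le\sqrt{L\la\tau}$.
Put $\delta=\la^{3/2}/\sqrt\tau$ and $\beta=|x-y|^2/(2\si^2\tau^2)$. Then
$$p_\tau(x,y)=\theta^{-1}g_\tau(y-x)\,c_x(\beta)c_y(\beta)\,e^{\tO(\delta+\delta^2)}.$$
The hidden power does not depend on $C_0$.
\end{prop}
\pf
Run independent walks from $x$ and $y$ until they hit $\C_0$, at $x'$ and $y'$.
Let $\Theta$ be the sum of the two hitting times. By reversibility,
\begin{equation}\label{dec}
p_\tau(x,y)=E[p_{\tau-\Theta}(x',y');\Theta<\tau]+P_x(X_\tau=y,H>\tau).
\end{equation}
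We have $|x-x'|+|y-y'|\lesssim\la$, and the last term vanishes unless $|x-y|\lesssim\la$.
Put $\xi=(y-x)/(\si^2\tau)$, so that $|\xi|\la\lesssim\delta$ and $\la|\xi|^4\tau\lesssim\delta^2$.
For $\Theta\le\tau/2$,
\begin{equation}\label{expo}
\frac{|x'-y'|^2}{2\si^2(\tau-\Theta)}=\beta\tau+\beta\Theta+\frac{\beta\Theta^2}{\tau-\Theta}+\tO(\delta).
\end{equation}

{\it Case 1: $\delta\le L^{-C_3}$, with $C_3$ large.}
For $\Theta\le\tau/2$, (\ref{llt}) applies with $\ep\lesssim\delta$.
By (\ref{expo}), this part of (\ref{dec}) equals $\theta^{-1}g_\tau(y-x)c_xc_y$ up to a relative error
$$\tO\big(\delta+\tilde E[\Theta/\tau+\sqrt\beta\,\Theta/\sqrt\tau]\big).$$
This is $\tO(\delta)$ by (\ref{cx}).
By (\ref{davies}), the rest of (\ref{dec}) has relative size at most $C\tau(\tilde P+P)(\Theta>\tau/2)$.
Reweighting makes $\Theta$ stochastically smaller, so (\ref{tail}) bounds this by $\delta$.

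{\it Case 2: $\delta>L^{-C_3}$.}
Now $\log\tau\lesssim\delta^2$, so powers of $\tau$ do not matter.
The upper bound follows by inserting (\ref{davies}) in (\ref{dec}).
(If $|x-y|\lesssim\la$, the claimed upper bound exceeds $1$ by (\ref{cx}).)

For the lower bound, we show that for $x,y\in\C_0$ with $|x-y|\le2\sqrt{L\la\tau}$, and $\tau/2\le t\le\tau$,
\begin{equation}\label{corelow}
p_t(x,y)\ge\exp\big(-|x-y|^2/(2\si^2t)-L^C\delta^2\big).
\end{equation}

We start with a crude bound.
For $\eta>0$ let $v(z)=E_ze^{-\eta^2H_y}$, where $H_y$ is the hitting time of $y$. Then $\LL v\le\eta^2v$.
Test with $\zeta^2/v$, where $\zeta$ is a cutoff, and use the identity, with $r=v(z')/v(z)$,
$$(v(z)-v(z'))\Big(\frac{\zeta(z)^2}{v(z)}-\frac{\zeta(z')^2}{v(z')}\Big)=(\zeta(z)-\zeta(z'))^2-\Big(\zeta(z)\sqrt r-\frac{\zeta(z')}{\sqrt r}\Big)^2.$$
It follows that the energy of $\log v$ on $\{\zeta=1\}$ is at most $\E(\zeta)+\eta^2\|\zeta\|^2$.
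By (C2), $v(x)\ge e^{-A}$ with $A=L^C(1+\eta|x-y|)$.
Hence $P_x(H_y\le2A/\eta^2)\ge e^{-A}/2$.
Also $p_s(y,y)\ge e^{-L}$ for $s\le\tau$, by (\ref{CV}) and Cauchy--Schwarz. So
\begin{equation}\label{crude}
p_s(x,y)\ge e^{-3A}\qquad\text{for }2A/\eta^2\le s\le\tau.
\end{equation}

Choose large constants $a_1\ll a_2\ll a_3\ll C_0$.
If $|x-y|\le L^{a_2}\la^{3/2}$, then (\ref{crude}) with $\eta=L^{a_3}\la^{3/2}/\tau$ proves (\ref{corelow}).

Otherwise, translate the segment $[x,y]$ sideways by $\tO(\la)$ so that it stays at distance $3L$ from $D$.
Every point of it is then within $2L$ of $\C_0$.
Put
$$d_{\min}=L^{a_1}/|\xi|,\qquad d_{\max}=L^{-a_1}/(\la|\xi|^3),\qquad n_0=L^{-a_1}/|\xi|.$$
Since $\tau\ge\tau_0$, both $d_{\max}$ and $|x-y|$ are much larger than $d_{\min}$.
Divide the segment into the least possible number of equal pieces of length at most $d_{\max}$. This number is $\lesssim\delta^2$.

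Give a piece of length $d$ the concentric square $U$ of side $4d$, and call the piece loaded if $n(U)>n_0$.
Bisect loaded pieces repeatedly, as long as the length stays above $d_{\min}$.
A defect of side $r$ meets at most $C(1+r/d)$ of the squares $2U$ of one generation.
Since $n_0\le d$, we get $\sum\min(n(U),n_0)\lesssim\la$ in each generation.
So the total number of loaded pieces is $\lesssim|\xi|\la$.

Cross the final loaded pieces, and the two gaps at $x$ and $y$, by (\ref{crude}) with $\eta=|\xi|$.
This costs a factor $\exp(-L^C(1+|\xi|\la))$.
It takes at most the time $t_c=L^C(1+|\xi|\la)/|\xi|^2$, and $t_c\le t/2$ by the choice of $a_2$.

Cross all other pieces at speed $V=|x-y|/(t-t_c)$, and spend any remaining time at $y$.
Each of these pieces satisfies the hypotheses of Lemma \ref{L2}, with $\ep\lesssim L^{-a_1/2}$ and duration at least $cL^{a_1}|\xi|^{-2}$.
By (\ref{llt}), a piece of length $d$ costs a factor at least $\exp(-dV/(2\si^2)-L^C)$.
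There are $\tO(\delta^2)$ pieces in all, and
$$|x-y|V\le|x-y|^2/t+C|\xi|^2t_c.$$
This proves (\ref{corelow}).

Return to general $x,y$, and use (\ref{corelow}) in (\ref{dec}).
If $|x-y|>L^{a_2}\la^{3/2}$, then $2\tilde E\Theta\le\tau/2$ by (\ref{cx}).
The event $\Theta\le2\tilde E\Theta$ has $\tilde P$-probability at least $1/2$, and $\beta\Theta^2/\tau\lesssim\delta^2$ on it.
So (\ref{expo}) gives the claim.
Otherwise $\beta\tau\lesssim\delta^2$, and it is enough to show $P(\Theta\le\tau/2)\ge\exp(-L^C\delta^2)$.
This follows from (\ref{cx}) with $\beta'=L^{a_3}\la^3/\tau^2$, because
$$P(\Theta\le\tau/2)\ge Ee^{-\beta'\Theta}-e^{-\beta'\tau/2}.\qquad\Box$$

\subsection{Long times}\label{s35}
Here we apply Subsection \ref{s33} to the chart $\Psi$ of Lemma \ref{chart}(a).
This gives relative errors $\la^C/\sqrt\tau$, and we must improve $\la^C$ to $\sqrt\la$.
All points below lie in $Q(0,T^{5/4})$, and all statements hold w.h.p.
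For a large constant $K_2$, let $N(y)=N(Q_y)$, where $Q_y$ is the square of side $\la^{K_2}$ centred at $y$.

\begin{lem}\label{osc}
The oscillation of $\chi$ on $Q(y,10S)$ is $\lesssim\sqrt\la+N(y)$.
\end{lem}
\pf
Take the chart $\Phi$ of Lemma \ref{chart}(b) on $Q_y$.
Solve $\LL v=-\LL\Phi$ in $\C\cap Q_y$, with $v=0$ outside.
By (C3) and (\ref{sup}), $|v|\lesssim\sqrt\la+N(y)$ on $\C_0$, and $|v|\le\la^C$ everywhere.

The function $\Psi-\Phi-v$ is harmonic in $Q_y$ and bounded by $\la^C$.
Use (\ref{llt}) for the chart $\Psi$, at time $S^2\la^{C'}$ with $C'$ large.
It shows that the laws of two walks started in $Q(y,20S)$ are at total variation distance at most $\la^{-C-1}$.
For $K_2$ large these walks stay in $Q_y$ up to a negligible probability.
So the harmonic function has oscillation at most $1$ on $Q(y,20S)$.

This proves the bound on $\C_0$.
The components of $D$ have diameter $\lesssim N(y)$, so the maximum principle for $\Psi$ extends it to $\C$. $\Box$

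\medskip
Let $\bar f(y)$ be the mean of $f$ over the cell containing $y$, in a grid of squares of side $S$, averaged over all lattice translates of the grid.
This is a convolution, so $m:=\theta^{-1}\overline{1_\C}$ satisfies $m-1=\operatorname{div}\bar b$.
For a square $Q$ of side $r\ge S_1:=\la^{K_2+10}$ put
$$\mathsf E_Q(y)=\sqrt\la+N(y)+|\bar\chi(y)-\chi_Q|+|\bar b(y)-b_Q|.$$
By Lemma \ref{osc},
\begin{equation}\label{pt}
|\chi(z)-\chi_Q|\lesssim\mathsf E_Q(y)\qquad\text{for }|z-y|\le5S.
\end{equation}

By Lemma \ref{large}, $\bar\chi$ and $\bar b$ have mean oscillation $\lesssim\sqrt\la$ on squares of every size.
The truncation of $N$ at its bound $\tO(\la)$ is a field of range $C\la^{K_2}$.
Hoeffding's inequality and (\ref{Nmom}) therefore give two estimates.
The mean of $N$ is $\lesssim1$ on squares of side at least $S_1$.
The mean of $\exp(N/((\log\la)^C\sqrt\la))$ is at most $3$ on squares of side at least $e^{\sqrt\la/2}$.
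Together with the John--Nirenberg inequality, this yields the following.
\begin{itemize}
\item[(E1)] $\mathsf E_Q\lesssim\la^{3/2}$ on $Q$. Its mean on a subsquare of side $d\ge S_1$ is $\lesssim\sqrt\la\,(1+\log(r/d))$.
\item[(E2)] The mean on $Q$ of $\exp(\mathsf E'_Q/((\log\la)^C\sqrt\la))$ is at most $C$. Here $\mathsf E'_Q=\mathsf E_Q$ if $r\ge e^{\sqrt\la/2}$, and $\mathsf E'_Q=\mathsf E_Q-N$ otherwise.
\end{itemize}
In particular, (\ref{pt}) and (E1) prove the last assertion of Proposition \ref{mid}.

\begin{lem}\label{avg}
Let $F$ be supported in a square of side $r\ge S_1$, with $|F|\le1$ and $|\nabla F|\le1/r$. Then
$$|\ip{F\circ\Psi}{\Gamma_\Psi-\si^2I}|+\Big|\ip{F\circ\Psi}1-\theta\int F\Big|\lesssim\sqrt\la\,r.$$
\end{lem}
\pf
Let $Q$ be the tripled square.
By Caccioppoli's inequality, $\Psi$ has energy at most $CS^2$ in each cell of side $S$.
So (\ref{pt}) and (E1) give
$$\sum_Q(1+|\Gamma_\Psi|)(1+|\chi-\chi_Q|)\lesssim\sqrt\la\,r^2.$$
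We may therefore replace $F\circ\Psi$ by $\phi=F(\cdot+\chi_Q)$.
Use (\ref{sbp1}), and (\ref{sbp2}) with $\Phi=\Psi-\chi_Q$.
They give $\sum\phi\,\Gamma_\Psi=2\sum\phi\,j+\tO(\sqrt\la\,r)$.
Finally $j-\bar aI=\Xi+\bar a\nabla\chi$ and $\|\nabla\phi\|\le C$, so Lemma \ref{large} gives both claims. $\Box$

\begin{prop}\label{long}
Let $K_4$ be large, $\tau_1/2\le\tau\le T$ and $|x-y|\le(\log\la)\sqrt{\la\tau}$.
Put $u^2=1+|\Psi(y)-\Psi(x)|^2/\tau$. Then
$$p_{2\tau}(x,y)=\theta^{-1}g_{2\tau}(\Psi(y)-\Psi(x))\big(1+\tO(\sqrt\la\,u^2/\sqrt\tau)\big).$$
\end{prop}
\pf
Use (\ref{prod}), and put $F=\bar k_\tau$. By Lemma \ref{L2},
$$\ip{k_\tau}{k'_\tau}=\theta^{-1}\ip{k_\tau+k_\tau'}{F\circ\Psi}-\theta^{-2}\ip{F\circ\Psi}{F\circ\Psi}+\tO(\la^C\tau^{-2}).$$
Lemma \ref{avg} extends to Gaussian bumps by a partition of unity.
It gives $\ip{F\circ\Psi}{F\circ\Psi}=\theta g_{2\tau}(0)+\tO(\sqrt\la\,\tau^{-3/2})$.
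By (\ref{duh}) and symmetry, it remains to show that
\begin{equation}\label{goal}
\Big|\int_0^\tau\ip{k_s}{\mathcal R_{-\xi}F_s}\,ds\Big|\lesssim\sqrt\la\,u^2\tau^{-3/2}.
\end{equation}

Let $t_0=\la^{K_3}\ge S_1^2$.
The times $s\le t_0$ contribute at most $t_0\la^C\tau^{-2}$.
For $s\ge t_0$ we replace $k_s$ by $\theta^{-1}\bar k_s\circ\Psi$.
To justify this on an interval $[3t/4,t]$, apply Lemma \ref{L2} at time scale $t$.
By (\ref{CV}), passing to the smaller killing square is negligible.
We get $\int(\NN(w_s)+\|w_s\|_1/t)\,ds\le\la^Ct^{-1/2}$ on this interval.
By (\ref{res}), the total cost of the replacement is at most $\la^Ct_0^{-1/2}\tau^{-3/2}$.
Choose $K_3$ and then $K_4$ large, so that both errors are at most $\tau^{-3/2}$.

Since $\Psi$ is harmonic, one more term in Taylor's formula gives
$$\mathcal R_{-\xi}F_s=\tfrac12A_2:(\Gamma_\Psi-\si^2I)+\tfrac16A_3:\sum_{z'\sim z}(\Psi(z')-\Psi(z))^{\otimes3}+\tO(\la^C\tau^{-3}).$$
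The function $\bar k_sA_2$ is a Gaussian bump of width $\sqrt s$ and height at most $Cu^2\tau^{-2}s^{-1}$.
By Lemma \ref{avg}, the first term contributes $\tO(\sqrt\la\,u^2\tau^{-2}s^{-1/2})$ at time $s$.
The cubic term is antisymmetric in $z,z'$.
After summation by parts, it contributes at most $\la^C\tau^{-5/2}s^{-1/2}$.
Integration in $s$ proves (\ref{goal}). $\Box$

\subsection{Coupling of midpoints}\label{s36}
We use the superposition principle \cite[Theorem 8.2.1]{AGS}.
If probability measures $(\nu_t)$ on $\R^2$ solve $\partial_t\nu+\operatorname{div}(v\nu)=0$ with $v$ square integrable, then they are the marginals of a random integral curve of $v$.
Let $\gamma$ be the standard Gaussian measure.
Its Ornstein--Uhlenbeck semigroup is $O_tf(x)=Ef(e^{-t}x+r_tG)$, where $r_t=\sqrt{1-e^{-2t}}$. We have
\begin{equation}\label{ou}
\nabla O_tf(x)=\frac{e^{-t}}{r_t}E[Gf(e^{-t}x+r_tG)],\qquad\int_0^\infty\frac{e^{-t}}{r_t}\,dt=\frac\pi2.
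\end{equation}

\begin{lem}\label{transport}
(a) Let $\nu$ be a measure on a lattice square of dyadic side $r$, and let $A\ge1$.
Suppose that $|\nu(Q')-\theta|Q'||\le A\cdot\mathrm{side}(Q')$ for all dyadic subsquares $Q'$.
Then a Markov kernel which moves points by at most $CA\log r$ maps $\nu$ to a multiple of Lebesgue measure on the square.

(b) Let $f\gamma$ be a probability measure with $|\log f(x)-\log f(y)|\le\delta^2+\delta(1+|x-y|)$ for all $x,y$.
Then $f\gamma$ and $\gamma$ can be coupled within distance $C\delta$.
\end{lem}
\pf
(a) Let $\nu_s$ spread $\nu$ uniformly over each dyadic square of side $s$.
Start from $s$ of order $A$, large enough that the densities are at least $\theta/2$.
On each square of side $2s$, the difference $\nu_s-\nu_{2s}$ has mean zero and density at most $CA/s$.
So it is the divergence of a field bounded by $CA$, with no flux through the boundary.
Linear interpolation then moves points by at most $CA$ at each scale.

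(b) The measures $(O_tf)\gamma$ solve the continuity equation with $v=-\nabla\log O_tf$.
By (\ref{ou}), it suffices to show that $G$ has mean at most $C\delta$ after reweighting by $f(y+r_tG)$, for every $y$.
For $\delta\le1$, this follows by expanding $f(y+r_tG)/f(y)$ about $1$.
For $\delta\ge1$, the reweighted law has relative entropy at most $C\delta^2+\delta\tilde E|G|$.
The entropy inequality gives $\tilde E|G|^2\le C\delta^2+C\delta\tilde E|G|$, and the claim follows. $\Box$

\medskip\noindent{\it Proof of Proposition \ref{mid}.}
Propositions \ref{short} and \ref{long}, with (\ref{cx}), give $p_{2\tau}(x,y)\ge T^{-C}$.
By (\ref{CV}), $\mu$ has mass at most $T^{-10}$ outside a square $Q_*$ of dyadic side about $K'\sqrt{\la\tau}$, centred near $(x+y)/2$, if $K'$ is a large constant.
The changes of measure made below outside $Q_*$ have total variation at most $T^{-6}$.

(a) Take a chart centred at $x$ as in Subsection \ref{s34}.
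By Proposition \ref{short}, on $Q_*$,
$$\mu(z)=g_{\tau/2}\big(z-\tfrac12(x+y)\big)\,M(z)\,\pi_z\,e^{\tO(\delta+\delta^2)}.$$
Here $\pi_z\in[0,1]$ is the product of the two factors $c_z$, and it equals $1$ off $D$.
The function $M$ is a constant times
$$c_x\Big(\frac{|z-x|^2}{2\si^2\tau^2}\Big)\,c_y\Big(\frac{|z-y|^2}{2\si^2\tau^2}\Big).$$
By (\ref{cx}), $|\nabla\log M|\lesssim\la^{3/2}/\tau=\delta/\sqrt\tau$.

By (C4), the measure with weights $\pi_z$ on $\C\cap Q_*$ satisfies Lemma \ref{transport}(a) with $A\lesssim\la$.
Apply its kernel to $Z$ to get a point $Y$.
A displacement $\tO(\la)$ changes the Gaussian factor and $M$ by $e^{\tO(\delta+\delta^2)}$.
So $(Y-\frac12(x+y))/\varsigma$ has law $f\gamma$ on a square, where $f$ satisfies Lemma \ref{transport}(b) with $\tO(\delta)$ in place of $\delta$.
Extend $f$ to $\R^2$ by composing with the projection onto this square, and normalize.
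The resulting error is $\lesssim\la+\delta\sqrt\tau\lesssim\la^{3/2}$.

(b) Apply Lemma \ref{transport}(a) to counting measure on $\C$, in each cell of a randomly translated grid of side $S$.
By (C4), this moves $Z$ to a point $Y$ with $|Y-Z|\lesssim\sqrt\la+N(Y)$.
It maps counting measure to $\theta m(y)\,dy$, and $|m-1|\lesssim\la/S$.
We regard lattice functions as constant on unit cells.
The exception is $\bar b$, whose components we interpolate linearly across each unit cell, so that $\operatorname{div}\bar b=m-1$ on $\R^2$.

Put $Q=4Q_*$ and
$$W=\big(Y+\chi_Q-\tfrac12(\Psi(x)+\Psi(y))\big)/\varsigma.$$
By (\ref{pt}), the error to be estimated is $\lesssim\mathsf E_Q(Y)+\varsigma|W-G|$.
We use $w$ for the variable corresponding to $W$.
By Proposition \ref{long} and (\ref{pt}), on the image of $Q_*$ the law of $W$ is $m(1+e_1)\gamma$, where
\begin{equation}\label{e1}
\varsigma|e_1(w)|\lesssim\sqrt\la\,(u^2+|w|^2)+(1+|w|)\,\mathsf E_Q1_Q.
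\end{equation}

Let $\hat b=\zeta(\bar b-b_Q)/\varsigma$, where the cutoff $\zeta$ equals $1$ on $Q_*$ and vanishes outside $2Q_*$.
Outside the image of $Q_*$, replace the density of $W$ with respect to $\gamma$ by $1+\operatorname{div}\hat b$, and normalize.
We obtain a density $f\in[1/2,2]$ with
$$(f-1)\gamma=\operatorname{div}(\hat b\gamma)+e_2\gamma.$$
Here $e_2$ also satisfies (\ref{e1}), and $\int e_2\,d\gamma=0$.
Thus $e_2\gamma=\operatorname{div}(V\gamma)$ with $V=-\int_0^\infty\nabla O_te_2\,dt$.

We estimate $V$ by (\ref{ou}) and (E1).
If $\varsigma r_t\ge S_1$, the Gaussian averages of $\mathsf E_Q$ are $\lesssim\sqrt\la\,(1+\log(1/r_t))$.
The remaining values of $t$ have weight at most $CS_1/\varsigma$ in (\ref{ou}), so the maximum bound suffices for them when $K_4$ is large.
Hence
$$\varsigma|V(w)|\lesssim\sqrt\la\,(u^2+|w|^2).$$

The linear interpolation from $f\gamma$ to $\gamma$ has densities in $[1/2,2]$, and its speed is at most $2|\hat b+V|$.
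The density of $\gamma$ is at most $C\la$ times the uniform density on the image of $Q$.
So (E2) also holds under $\gamma$, after one more factor $\log\la$ is put into the scale.
The superposition principle and Jensen's inequality give a coupling with
$$E\exp\Big(\frac{\varsigma|W-G|}{(\log\la)^C\sqrt\la}-u^2\Big)\le C.$$
In the same way, $\mathsf E'_Q(Y)$ has a bounded exponential moment at the scale $(\log\la)^C\sqrt\la$.
The difference $\mathsf E_Q-\mathsf E'_Q$ is $\lesssim\la$, and it vanishes if $\log\tau>\sqrt\la$.
This proves (b).

The argument used only the Gaussian form of $\mu$ given by Proposition \ref{long}.
It therefore applies equally to $\mu=p_\tau(x,\cdot)$. $\Box$

\end{document}
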